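# Bresinsky's problem and the type of almost Gorenstein monomial curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bresinsky asked in 1975 whether the number of defining equations of a Gorenstein monomial curve is bounded in terms of its embedding dimension $e$. We show that the answer is no for every $e\ge 8$, and yes for $e=5$, the first open case. The same construction shows that the Cohen–Macaulay type of almost Gorenstein monomial curves is unbounded for every fixed $e\geq 8$. This answers questions of Moscariello and Stamate.

## 1. Introduction

Let $S=\langle n_1,\dots,n_e\rangle$ be a numerical semigroup with $e\ge2$ minimal generators, and let $\Bbbk$ be a field. Write $b_i(S)$ for the Betti numbers of $\Bbbk[S]$ over $\Bbbk[X_1,\dots,X_e]$. Thus $b_1(S)$ is the minimal number of relations of $S$. The last Betti number $b_{e-1}(S)$ is the *type* $t(S)$. It counts the *pseudo-Frobenius numbers*: the integers $f\notin S$ with $f+n_i\in S$ for all $i$.

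Let $F$ be the largest integer outside $S$, the Frobenius number, and put
$$L(S)=\{z\in\mathbb Z: z\notin S,\ F-z\notin S\}.$$
The semigroup is *symmetric* if $L(S)=\emptyset$. It is *almost symmetric* if every element of $L(S)$ is pseudo-Frobenius, and then $t(S)=|L(S)|+1$. These conditions say that $R=\Bbbk[[S]]$ is Gorenstein [13], respectively almost Gorenstein [1].

For each $e\ge4$, both $b_1$ and $t$ are unbounded among all numerical semigroups (see [16, §2]). Two basic questions ask whether symmetry restores boundedness.

**Question 1** (Bresinsky [2]). For symmetric $S$, is $b_1(S)$ bounded by a function of $e$?

**Question 2** (Moscariello [14]). For almost symmetric $S$, is $t(S)$ bounded by a function of $e$?

Moscariello and Sammartano call Question 1 "arguably the oldest open problem in the theory of numerical semigroups" [16, §4]. Question 2 can be read as a question about $B=\mathfrak m:\mathfrak m$, where $\mathfrak m$ is the maximal ideal of $R$. D'Anna and Strazzanti [8] proved that $R$ is almost Gorenstein if and only if $\mathfrak m$ is a canonical module of $B$. In that case the type of $B$ is at most $e$. Question 2 asks whether the number of generators of $B$ as an $R$-module, which is $t(S)+1$, is also controlled by $e$.

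**Previous results.**

- For $e=3$, one has $b_1\le3$ and $t\le 2$ (Herzog [11]).
- For $e=4$, symmetric semigroups have $b_1\in\{3,5\}$ [2], and almost symmetric ones have $t\le3$ [14] and $b_1\le 7$ [9, 12]. In general $b_1\le 9t+4$ (Bresinsky [4]), recently improved to $t-11\le b_1\le 4t+5$ (Chomicz [7]).
- For $e=5$, symmetric semigroups satisfying the extra hypothesis $n_i+n_j=n_k+n_l$, with distinct indices, have $b_1\le13$ (Bresinsky [3]). Almost symmetric semigroups have $t\le473$ (Moscariello [15]).

Question 1 was open for every $e\ge5$, and Question 2 for every $e\ge6$.

**New results.** For coprime integers $1\le x<y$, define
$$S(x,y)=\big\langle\, x^3+y^3+\varepsilon_1x^2+\varepsilon_2xy+\varepsilon_3y^2\ :\ \varepsilon\in\{0,1\}^3\,\big\rangle .$$
This is a numerical semigroup of embedding dimension $8$.

**Theorem A.** *The semigroup $S(x,x+1)$ is symmetric. For $x\ge2$, over any field, its Betti numbers are*
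$$1,\quad 12x+15,\quad 60x+46,\quad 120x+70,\quad 120x+70,\quad 60x+46,\quad 12x+15,\quad 1 .$$
*For every $e\ge8$ there is a sequence of symmetric semigroups of embedding dimension $e$ along which $b_1,\dots,b_{e-2}$ all tend to infinity.*

**Theorem B.** *For odd $x$, the semigroup $S(x,x+2)$ is almost symmetric of type $6x+7$. For every $e\ge8$ there are almost symmetric semigroups of embedding dimension $e$ and arbitrarily large type.*

**Theorem C.** *Every numerical semigroup of embedding dimension $5$ and type $t$ satisfies*
$$b_1\le 21870\,t^2+5,\qquad b_3\le 21875\,t,\qquad b_2=b_1+b_3-t-1 .$$
*In particular, Question 1 has a positive answer for $e=5$. By [15], all Betti numbers of almost symmetric semigroups with $e=5$ are bounded.*

For example, $S(2,3)=\langle35,39,41,44,45,48,50,54\rangle$ is symmetric with $39$ minimal relations. The semigroup $S(1,3)=\langle 28,29,31,32,37,38,40,41\rangle$ is almost symmetric of type $13$.

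Almost symmetric semigroups are nearly Gorenstein. Hence Theorems A and B also give negative answers to the boundedness questions for that class, [18, Question 3.7] and [17, Question 4.1]. Theorem A also answers negatively the uniform boundedness problem of [16, §6], which asks whether, in a family of fixed embedding dimension, $b_1,\dots,b_{e-1}$ must be all bounded or all unbounded.

We have not optimized the constants in Theorem C. We do not decide Questions 1 and 2 for $e=6,7$.

## 2. Counting relations

A *relative ideal* of $S$ is a nonempty set $E\subset\mathbb Z$, bounded below, with $E+S\subseteq E$. It gives a graded module $\Bbbk[E]$ over $P=\Bbbk[X_1,\dots,X_e]$, where $\deg X_i=n_i$. Write $b_i(E)$ for its Betti numbers. For $u\in\mathbb Z$ consider the simplicial complex
$$\Delta_u=\Big\{G\subseteq\{1,\dots,e\}: u-\sum_{i\in G}n_i\in E\Big\}.$$
The degree $u$ part of the Koszul complex of $\Bbbk[E]$ is the augmented chain complex of $\Delta_u$, shifted by one. This gives the standard formula (cf. [6])
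$$b_1(E)=\sum_u\big(\#\{\text{connected components of }\Delta_u\}-1\big),\tag{1}$$
where $u$ runs over the integers for which $\Delta_u$ has a vertex.

## 3. The semigroups $S(x,y)$

Fix coprime $1\le x<y$ and put $S=S(x,y)$. Set
$$m=x^3+y^3,\qquad \sigma=x+y-1,\qquad \varphi(p)=x^2p_1+xyp_2+y^2p_3\quad(p\in\mathbb Z^3),$$
and let $\Gamma=\varphi(\mathbb N^3)$. For $p\in\mathbb N^3$ write $|p|=\max_i p_i$, and let $C_k=\{0,\dots,k\}^3$.

The generators of $S$ are $n_\varepsilon=m+\varphi(\varepsilon)$ for $\varepsilon\in C_1$. Their gcd divides $x^2$ and $y^2$, so it is $1$. The sums of $k$ elements of $C_1$ are exactly the elements of $C_k$. Hence
$$S=\{km+\varphi(p): k\ge0,\ p\in C_k\}.\tag{2}$$

The kernel of $\varphi$ is generated by $(y,-x,0)$ and $(0,y,-x)$. Indeed, $\varphi(v)=0$ forces $y\mid v_1$, and if $v_1=0$ it forces $xv_2+yv_3=0$. It follows that $\varphi$ is injective on $C_{y-1}$.

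In particular the eight numbers $n_\varepsilon$ are distinct. They lie in $[m,2m)$, since $x^2\le x^3$ and $xy+y^2<y^3$. So they generate $S$ minimally.

The three vectors
$$v^{(1)}=(\sigma,y-1,y-1),\qquad v^{(2)}=(x-1,\sigma,y-1),\qquad v^{(3)}=(x-1,x-1,\sigma)$$
have the same image under $\varphi$. Call it $g$.

**Lemma 3.1.** *If $v\in\mathbb N^3$ and $\varphi(v)=g+jm$ with $j\in\mathbb Z$, then $j\ge0$ and $|v|\ge\sigma$.*

*Proof.* Since $m=\varphi(x,0,y)$, there are integers $a,b$ with
$$v=v^{(3)}+j(x,0,y)+a(y,-x,0)+b(0,y,-x).$$
Put $c=j+1$. Then
$$v+(1,1,1)=\big(cx+ay,\ \ (1-a)x+by,\ \ (1-b)x+cy\big),$$
and all three entries are positive.

If $c\le0$, the first entry forces $a\ge1$. The second then forces $b\ge1$, so the third is not positive. Hence $c\ge1$, that is, $j\ge0$.

Suppose all entries are less than $x+y$. The third forces $b\ge1$. The second then forces $a\ge1$, so the first is at least $x+y$. This contradiction shows $|v|\ge\sigma$. ∎

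Put $F=(\sigma-1)m+g$. We will see that this is the Frobenius number when $y-x\le2$. For now we note that
$$F\notin S.\tag{3}$$
Indeed, if $F=km+\varphi(v)$ with $v\in C_k$, the lemma gives both $k\le\sigma-1$ and $k\ge|v|\ge\sigma$.

Now let
$$T=\{\tau\in\Gamma: g-\tau\in\Gamma\}.$$
This set has the involution $\tau\mapsto\tau^*=g-\tau$. If $\tau\in T$ and $\tau+jm\in\Gamma$, then $g+jm\in\Gamma$. So Lemma 3.1 gives
$$\tau\in T,\quad \tau+jm\in\Gamma\quad\Longrightarrow\quad j\ge0.\tag{4}$$

**Lemma 3.2.** *The set $T$ is a complete system of residues modulo $m$. It is the disjoint union of*
$$T_1=\varphi(C_{y-1})\qquad\text{and}\qquad T_2=g-\varphi(C_{x-1}).$$

*Proof.* By (4), distinct elements of $T$ are incongruent modulo $m$, so $|T|\le m$. For $p\in C_{y-1}$ we have $v^{(1)}-p\in\mathbb N^3$, so $T_1\subseteq T$. Applying the involution gives $T_2\subseteq T$.

A common element of $T_1$ and $T_2$ would give $g=\varphi(p+q)$ with $|p+q|\le\sigma-1$, contrary to Lemma 3.1. Finally, $|T_1|+|T_2|=y^3+x^3=m$. ∎

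This decomposition is reminiscent of the classical tiling of space by cubes of two sizes. Define $h:T\to\mathbb N$ by
$$h(\varphi(p))=|p|\quad(p\in C_{y-1}),\qquad h(g-\varphi(q))=\sigma-|q|\quad(q\in C_{x-1}).$$

**Proposition 3.3.** *Let $\tau\in T$ and $k\in\mathbb Z$. Then $km+\tau\in S$ if and only if $k\ge h(\tau)$. Moreover, $h(\tau)m+\tau$ is a sum of $h(\tau)$ generators.*

*Proof.* For sufficiency and the last assertion, it is enough to show $\tau\in\varphi(C_{h(\tau)})$. This is clear for $\tau\in T_1$. If $\tau=g-\varphi(q)\in T_2$, choose $i$ with $q_i=|q|$. The $i$-th entry of $v^{(i)}-q$ is $\sigma-|q|$. Its other entries lie between $0$ and $y-1\le\sigma-|q|$. So $v^{(i)}-q\in C_{h(\tau)}$.

Conversely, suppose $km+\tau\in S$ with $k<h(\tau)$. If $\tau=g-\varphi(q)\in T_2$, adding $|q|m+\varphi(q)\in S$ and a nonnegative multiple of $m$ gives $F\in S$. This contradicts (3).

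If $\tau=\varphi(p)\in T_1$, write $km+\tau=lm+\varphi(v)$ with $v\in C_l$. By (4), $l\le k<|p|$. Thus $v\in C_{y-1}$ and $\varphi(v)\in T$. Lemma 3.2 gives $\varphi(v)=\varphi(p)$, so $v=p$. This contradicts $|v|\le l<|p|$. ∎

We record three consequences. First, $(h(\tau)+h(\tau^*))m+g\in S$, so (3) gives
$$h(\tau)+h(\tau^*)\ge\sigma.\tag{5}$$
Second, if $z=km+\tau$, then $F-z=(\sigma-1-k)m+\tau^*$. Therefore
$$z\notin S\ \text{ and }\ F-z\notin S\quad\Longleftrightarrow\quad \sigma-h(\tau^*)\le k\le h(\tau)-1.\tag{6}$$
No such $k$ exists when equality holds in (5).

Third, the involution interchanges $\varphi(C_{x-1})$ and $T_2$, and equality holds in (5) on both sets. So the involution preserves the remaining part of $T$, the *shell*
$$\Sigma=\varphi(C_{y-1}\setminus C_{x-1}),$$
and only the shell can contribute to (6).

**Corollary 3.4.** *$S(x,x+1)$ is symmetric, with Frobenius number $F$.*

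*Proof.* Here $\sigma=2x$, and $h=x$ on $\Sigma$. So equality holds in (5) throughout $T$. By (6), for every integer $z$, one of $z$ and $F-z$ lies in $S$. In particular every $z>F$ lies in $S$. Together with (3), this proves the claim. ∎

**Proposition 3.5.** *For all coprime $x<y$, one has $b_1(S(x,y))\ge y$.*

*Proof.* For $0\le i\le y-1$, consider the distinct elements
$$u_i=ym+\varphi(0,x,i)=ym+\varphi(y,0,i).$$
Write $u_i$ as a sum of $l$ generators $n_\varepsilon$, and let $v\in C_l$ be the sum of their indices $\varepsilon$. Then
$$\varphi(v)=\varphi(0,x,i)+(y-l)m .$$
Since $\varphi(0,x,i)\in T$, (4) gives $l\le y$. If $l<y$, then $\varphi(v)\in T$ as well, contrary to Lemma 3.2. Hence $l=y$.

Now $v-(0,x,i)\in\ker\varphi$, so $y\mid v_1$ and $v_1\in\{0,y\}$. Thus all generators in the sum have the same value of $\varepsilon_1$. Both values occur, by the two expressions for $u_i$. So $\Delta_{u_i}$ is disconnected, and (1) applies. ∎

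Corollary 3.4 and Proposition 3.5 already answer Bresinsky's question.

## 4. Proof of Theorem A

### The Betti numbers

Let $y=x+1$ and $x\ge2$, so that $\sigma=2x$. Write $\Bbbk[S]\subseteq\Bbbk[\xi]$ and put $D=\Bbbk[S]/(\xi^m)$. This is an Artinian Gorenstein ring. Its Betti numbers over $P'=\Bbbk[X_\varepsilon:\varepsilon\ne0]$ are the $b_i(S)$. By Proposition 3.3, it has a basis consisting of the $\xi^{w(\tau)}$, where $w(\tau)=h(\tau)m+\tau$ and $\tau\in T$.

**$D$ is standard graded.** Suppose $\sigma m+g$ is a sum of $l$ generators. Then $\varphi(v)=g+(\sigma-l)m$ for some $v\in C_l$, and Lemma 3.1 forces $l=\sigma$. Now $w(\tau)+w(\tau^*)=\sigma m+g$, and $w(\tau^*)$ is a sum of $h(\tau^*)$ generators. So every factorization of $w(\tau)$ has length $\sigma-h(\tau^*)=h(\tau)$.

Hence $D$ is a standard graded quotient of $P'$, with $\xi^{w(\tau)}$ in degree $h(\tau)$. Its socle degree is $2x$. Putting $a(k)=(k+1)^3-k^3$, we have
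$$\dim D_k=\dim D_{2x-k}=a(k)\qquad(0\le k\le x).\tag{7}$$

**Comparison with a Segre ring.** Let $A=\Bbbk[sZ^\varepsilon:\varepsilon\in C_1]\subset\Bbbk[s,Z_1,Z_2,Z_3]$ be the homogeneous coordinate ring of $\mathbb P^1\times\mathbb P^1\times\mathbb P^1\subset\mathbb P^7$. Its Hilbert series is
$$\sum_{k\ge0}(k+1)^3z^k=\frac{1+4z+z^2}{(1-z)^4}=\frac{Q(z)}{(1-z)^8},\qquad Q(z)=1-9z^2+16z^3-9z^4+z^6 .$$
It is a normal semigroup ring, hence Cohen–Macaulay by Hochster's theorem. It is a domain with symmetric $h$-vector, hence Gorenstein by Stanley's theorem. Both theorems are in [5].

By *row $j$* of a Betti table we mean the graded Betti numbers $\beta_{i,i+j}$. The table of $A$ occupies rows $0,1,2$, and row $2$ is dual to row $0$. It can therefore be read from $Q$: the total Betti numbers of $A$ are $1,9,16,9,1$. The ring $\bar A=A/(s)$ has the same table over $P'$, and $\dim\bar A_k=a(k)$.

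The map $sZ^\varepsilon\mapsto\xi^{n_\varepsilon}$ induces a graded surjection $\bar A\to D$. By (7), its kernel vanishes in degrees at most $x$. The long exact sequence of Tor then shows that the tables of $D$ and $A$ agree in all rows $j<x$.

Gorenstein duality gives $\beta_{i,d}(D)=\beta_{7-i,\,2x+7-d}(D)$. So in rows $j>x$ the table of $D$ agrees with the reflected table of $A$. Since $x\ge2$, the differences
$$\beta_{i,d}(D)-\beta_{i,d}(A)-\beta_{7-i,\,2x+7-d}(A)$$
vanish unless $d=i+x$. Let $r_i$ denote the difference for $d=i+x$.

**The middle row.** Use (7) and the identities $a(-1-k)=a(k)$ and $a(k)-a(2x-k)=(12x+6)(k-x)$. Comparing coefficients gives
$$H_D(z)=(1-z^{2x+1})H_{\bar A}(z)-(12x+6)\frac{z^{x+1}}{(1-z)^2},$$
where $H$ denotes the Hilbert series. Hence
$$\sum_{i,d}(-1)^i\beta_{i,d}(D)z^d=Q(z)-z^{2x+1}Q(z)-(12x+6)z^{x+1}(1-z)^5 .$$
The first two terms come from the table of $A$ and its reflection. Therefore $r_i=(12x+6)\binom5{i-1}$, and
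$$b_i(S)=b_i(A)+b_{7-i}(A)+(12x+6)\binom5{i-1}.$$
These are the numbers stated in Theorem A.

### Larger embedding dimension

We use a standard gluing, due to Watanabe [19]. Let $U$ be a symmetric semigroup of embedding dimension $e$. Choose an odd $c\in U$ that is not a minimal generator, and put $U'=2U\cup(c+2U)$, where $2U=\{2u:u\in U\}$. Then
$$\Bbbk[U']\cong\Bbbk[U][Y]/(Y^2-\xi^c).$$
The element $Y^2-\xi^c$ is a nonzerodivisor in the square of the homogeneous maximal ideal. So $U'$ has embedding dimension $e+1$, and the mapping cone gives $b_i(U')=b_i(U)+b_{i-1}(U)$. In particular $U'$ has type one. Iterating from $S(x,x+1)$ and letting $x\to\infty$ completes the proof. ∎

## 5. Proof of Theorem B

Let $x$ be odd and $y=x+2$. Then $\sigma=2x+1$ and $F=2xm+g$.

The shell $\Sigma$ has $a(x)$ elements with $h=x$ and $a(x+1)$ elements with $h=x+1$. By (5), the involution sends each element of the first kind to one of the second kind. So the set
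$$T_0=\{\tau\in\Sigma: h(\tau)=h(\tau^*)=x+1\}$$
has $a(x+1)-a(x)=6x+6$ elements, and equality holds in (5) outside $T_0$. By (6), the integers $z$ with $z\notin S$ and $F-z\notin S$ form the set
$$L=\{xm+\tau:\tau\in T_0\}.$$
This set consists of positive integers and is stable under $z\mapsto F-z$. Hence every integer greater than $F$ lies in $S$. So $F$ is the Frobenius number and $L=L(S)$.

Let $z\in L$, and suppose $z+n_\varepsilon\notin S$ for some $\varepsilon$. Then $z'=F-z-n_\varepsilon$ is not in $S$, since $F-z\notin S$. Thus $z'\in L$. Write $z=xm+\tau$ and $z'=xm+\tau'$. The equation $F=z+z'+n_\varepsilon$ becomes
$$g-m=\tau+\tau'+\varphi(\varepsilon)\in\Gamma,$$
contrary to Lemma 3.1. So every element of $L$ is pseudo-Frobenius, and $S$ is almost symmetric of type $6x+7$.

Now fix $k\ge0$ and take $x$ with $k\le3x+3$. Let $Z$ consist of the $k$ largest elements of $L$, and put $S'=S\cup Z$. By the symmetry of $L$, all elements of $Z$ exceed $F/2$. They are also pseudo-Frobenius numbers of $S$. So the sum of any two nonzero elements of $S'$ lies in $S$.

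It follows that $S'$ is a numerical semigroup with Frobenius number $F$, and that each element of $Z$ is a minimal generator. The $n_\varepsilon$ remain minimal generators, since they are less than $2m$ and all nonzero elements of $S'$ are at least $m$. Thus $S'$ has embedding dimension $8+k$.

Finally, $L(S')=L\setminus(Z\cup(F-Z))$. If $f\in L(S')$ and $z\in Z$, then $F-f\in L\setminus Z$, so $F-f<z$ and $f+z\in S$. Since $f$ is pseudo-Frobenius for $S$, it is therefore pseudo-Frobenius for $S'$. Hence $S'$ is almost symmetric of type $6x+7-2k$, which tends to infinity with $x$. ∎

## 6. Proof of Theorem C

In this section $S=\langle n_1,\dots,n_5\rangle$ is arbitrary, and $\mathbf n=(n_1,\dots,n_5)$. For a relative ideal $E$, let $\mu$ be its number of minimal generators, and put
$$\mathrm{PF}(E)=\{f\notin E: f+n_i\in E\text{ for all }i\},\qquad \nu=|\mathrm{PF}(E)|.$$
Since $\mathbb Z\setminus E$ is bounded above, every $z\notin E$ satisfies $f-z\in S$ for some $f\in\mathrm{PF}(E)$.

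**Theorem 6.1.** $\ b_1(E)\le 5\mu+30\cdot3^6\,\mu\nu^2$.

The proof attaches to each relation some factorizations involving pseudo-Frobenius numbers, in the spirit of Moscariello's row-factorization matrices [14]. It then interpolates between two relations whose data are congruent modulo $3$. This is a variant of the parity argument familiar from the Doignon–Bell–Scarf theorem [10].

*Proof.* We estimate the sum (1). Note that if $u=\gamma+v\cdot\mathbf n$ with $\gamma\in E$ and $v\in\mathbb N^5$, then the support of $v$ is a face of $\Delta_u$.

**Step 1: isolated vertices.** Suppose $\Delta_u$ is disconnected and $i$ is an isolated vertex. Then $u=\gamma+ln_i$ for a minimal generator $\gamma$ of $E$ and some $l\geq 1$.

For fixed $\gamma$ and $i$ there is at most one such $u$. Indeed, if $u<u'$ were two, any vertex $j\ne i$ of $\Delta_u$ would be joined to $i$ in $\Delta_{u'}$. So there are at most $5\mu$ such pairs $(u,i)$.

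A complex on at most five vertices has at most two components that are not points. Hence $b_1(E)\le5\mu+N$, where $N$ counts the $u$ for which $\Delta_u$ has two such components. In that case one component is an edge, and the other contains an edge. There are $10\cdot3=30$ ordered pairs of disjoint edges. After relabelling, it suffices to show that
$$\mathcal U=\{u:\ \{1,2\}\text{ is a connected component of }\Delta_u\text{ and }\{3,4\}\in\Delta_u\}$$
has at most $3^6\mu\nu^2$ elements.

We will use the following fact:
$$\text{for distinct }u,u'\in\mathcal U,\qquad u'-u\notin\langle n_1,n_2\rangle.\tag{8}$$
Otherwise $3$ would be joined to $1$ or $2$ in $\Delta_{u'}$.

**Step 2: interpolation.** For each $u\in\mathcal U$, choose an expression $u=\gamma+a\cdot\mathbf n$. Here $\gamma$ is a minimal generator of $E$, and $a\in\mathbb N^5$ has support exactly $\{1,2\}$.

For $j=3,4$ we have $u-n_1-n_j\notin E$. So we can choose $f_j\in\mathrm{PF}(E)$ and $c^j\in\mathbb N^5$ with
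$$f_j+n_1+n_j=u+c^j\cdot\mathbf n .$$
Since $u-n_1,\,u-n_j\in E$ and $f_j\notin E$, we have $c^j_1=c^j_j=0$. Thus the triple $(a,c^3,c^4)$ has eight coordinates that can be nonzero.

For fixed $(\gamma,f_3,f_4)$, these triples satisfy the two independent linear equations
$$(a+c^j)\cdot\mathbf n=f_j+n_1+n_j-\gamma\qquad(j=3,4).$$
So they lie in one coset of a lattice $\Lambda$ of rank $6$.

Suppose $|\mathcal U|>3^6\mu\nu^2$. Then two distinct $u,u'\in\mathcal U$ have the same $(\gamma,f_3,f_4)$, and their triples differ by $3(\alpha,\delta^3,\delta^4)$ with $(\alpha,\delta^3,\delta^4)\in\Lambda$. Put $d=(u'-u)/3$. Then
$$\alpha\cdot\mathbf n=d,\qquad\delta^j\cdot\mathbf n=-d .$$
By (8), $\alpha_1\alpha_2<0$. Interchanging $u$ and $u'$ if necessary, assume $\alpha_1<0<\alpha_2$.

Let $(a,c^3,c^4)$ be the triple of $u$. For $s=0,1,2,3$, set
$$u(s)=u+sd,\qquad a(s)=a+s\alpha,\qquad c^j(s)=c^j+s\delta^j .$$
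By convexity, these vectors lie in $\mathbb N^5$ and $a_1(s)\ge1$. Moreover $a_2(s)>\alpha_2$ for $s\ge1$, and
$$u(s)=\gamma+a(s)\cdot\mathbf n,\qquad f_j+n_1+n_j=u(s)+c^j(s)\cdot\mathbf n.\tag{9}$$

**Step 3: $|\delta^j_2|<\alpha_2$ for $j=3,4$.** We have $u(2)+\alpha_2n_2=u'+|\alpha_1|n_1$. If $c^j_2(2)\ge\alpha_2$, then (9) gives
$$f_j\in(u'-n_j)+(|\alpha_1|-1)n_1+S\subseteq E,$$
which is false. So $c^j_2(2)<\alpha_2$.

Since $c^j(1)$ and $c^j(3)$ are nonnegative, we also have
$$|\delta^j_i|\le c^j_i(2)\qquad\text{for all }i.\tag{10}$$
This proves the claim.

**Step 4: if $\{j,k\}=\{3,4\}$, then $\delta^j_k\,\delta^j_5<0$.** The vector $\delta^j$ is supported on $\{2,k,5\}$. If $\delta^j_k=\delta^j_5=0$, then $d$ is a multiple of $n_2$, contrary to (8).

Suppose both entries are nonnegative and one is positive. Then
$$u=u(1)-d=\gamma+(a(1)+\delta^j)\cdot\mathbf n .$$
By Step 3, the vector $a(1)+\delta^j$ is nonnegative. Its support contains $1$ and one of $k,5$. This contradicts $u\in\mathcal U$.

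If both entries are nonpositive and one is negative, the same argument applies to $u'=\gamma+(a(2)-\delta^j)\cdot\mathbf n$.

**Step 5: the contradiction.** Choose $\{j,k\}=\{3,4\}$ with $|\delta^j_5|\ge|\delta^k_5|$. By Step 4, $\delta^k_j\neq0$. Let $\eta=\pm1$ be its sign. Since $u(2)=u(2+\eta)+\eta\,\delta^k\cdot\mathbf n$, equation (9) gives
$$f_j+n_1+n_j=\gamma+v\cdot\mathbf n,\qquad v=a(2+\eta)+\eta\,\delta^k+c^j(2).$$
The coordinates of $v$ satisfy:

- $v_1=a_1(2+\eta)\ge1$;
- $v_2\ge\alpha_2-|\delta^k_2|>0$, by Step 3;
- $v_j=|\delta^k_j|\ge1$;
- $v_k=c^j_k(2)\ge0$;
- $v_5\ge|\delta^j_5|-|\delta^k_5|\ge0$, by (10).

Cancelling $n_1+n_j$ gives $f_j\in\gamma+S\subseteq E$, a contradiction. ∎

*Proof of Theorem C.* Taking $E=S$ gives $\mu=1$ and $\nu=t$. Hence $b_1(S)\le5+21870\,t^2$.

Next take the canonical ideal $E=\{z\in\mathbb Z: F-z\notin S\}$, where $F$ is the Frobenius number of $S$. Its minimal generators are the numbers $F-f$ with $f$ pseudo-Frobenius, and $\mathrm{PF}(E)=\{F\}$. So $\mu=t$ and $\nu=1$. The module $\Bbbk[E]$ is a canonical module of $\Bbbk[S]$, so its minimal resolution is dual to that of $\Bbbk[S]$. Therefore
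$$b_3(S)=b_1(E)\le21875\,t.$$
The formula for $b_2$ follows from $1-b_1+b_2-b_3+t=0$. ∎
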